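# Global weak solutions and partial regularity for the Yang–Mills flow in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimensions $n\ge5$, smooth solutions of the Yang–Mills flow can blow up in finite time. We prove that on any closed Riemannian manifold, with no smallness or symmetry assumption, the flow has a global weak solution that is smooth modulo gauge outside a closed set of parabolic codimension four. The solution agrees with the classical one until the first singular time and subconverges to a Yang–Mills connection as $t\to\infty$. This is the Yang–Mills counterpart of the Chen–Struwe theorem for harmonic maps. It is obtained by minimizing an exponentially weighted space-time energy.

## 1. Introduction

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$, let $G\subset U(N)$ be a compact Lie group with Lie algebra $\mathfrak g$, and let $\mathcal P\to M$ be a principal $G$-bundle. The Yang–Mills flow is
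$$\partial_tA=-D_A^*F_A,\qquad A(0)=A_0. \tag{1.1}$$

### Previous results

Smooth solutions exist for all time when $n=2,3$ (Råde [Rå]) and for holomorphic bundles over Kähler manifolds (Donaldson [Do]). For $n=4$, weak solutions were constructed by Struwe [St] and Hong–Tian–Yin [HTY], and Waldron [Wa1] excluded finite-time blow-up.

For $n\ge5$, finite-time blow-up occurs (Naito [Na], Grotowski [Gr]), and weak solutions need not be unique (Gastel [Ga]). Smooth flows satisfy a monotonicity formula and an $\varepsilon$-regularity theorem (Hamilton [Ha], Chen–Shen [CSh]). Consequently, limits of smooth flows are partially regular (Hong–Tian [HT], Kelleher–Streets [KS], Waldron [Wa2]). These results presuppose smooth solutions and do not continue a flow past a singularity.

The best general existence theorem I know for $n\ge5$ is due to Casey, Chan and Hong [CCH] (October 2026). For $A_0\in W^{1,n/2}$ it gives a solution up to the first time of curvature concentration, and a global solution if $\|F_{A_0}\|_{L^{n/2}}$ is small.

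For the harmonic map flow, Chen and Struwe [CSt] constructed global, partially regular weak solutions in every dimension in 1989. They penalize the constraint that the map lie in the target, a device with no evident counterpart for connections. To my knowledge, the corresponding problem for (1.1) has remained open for every $n\ge5$.

### The result

If $A$ is a connection of class $L^2$, its curvature, locally $F_A=dA+A\wedge A$, is a distribution. A *gauge* is a $G$-valued map $\sigma$ of class $W^{1,2}$ in a local trivialization. It acts by $A^\sigma=\sigma^{-1}(d\sigma+A\sigma)$. We use $|F|^2=\sum_{a<b}|F_{ab}|^2$ and write $\|\cdot\|$ for the $L^2(M)$ norm.

**Theorem 1.** *Let $n\ge4$, let $A_0$ be a connection on $\mathcal P$ of class $W^{1,2}\cap L^4$, and put $\mathcal E_0=\|F_{A_0}\|^2$. There is a path $A(t)$, $t\geq0$, of $L^2$ connections on $\mathcal P$, with $A(0)=A_0$ and $A-A_0\in W^{1,2}(0,T;L^2)$ for every $T$, that has the following properties.*

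**(a) Weak solution.** *For every $t\ge0$ we have $F_{A(t)}\in L^2$ and*
$$\|F_{A(t)}\|^2+2\int_0^t\|\partial_tA\|^2\le\mathcal E_0. \tag{1.2}$$
*For every $T$ and every smooth family $\psi(t)$, $0\le t\le T$, of $\operatorname{ad}\mathcal P$-valued 1-forms,*
$$\int_0^T\!\!\int_M\langle\partial_tA,\psi\rangle+\langle F_A,D_A\psi\rangle=0. \tag{1.3}$$

**(b) Partial regularity.** *There is a closed set $\Sigma\subset M\times(0,\infty)$ such that, near each point outside $\Sigma$, a time-independent gauge transforms $A$ into a smooth solution of the flow. The $(n-2)$-dimensional parabolic Hausdorff measure of $\Sigma$ is locally finite, and its time slices satisfy*
$$\sup_{t\ge\delta}\mathcal H^{n-4}(\Sigma_t)<\infty\qquad\text{for every }\delta>0 .$$

**(c) Consistency.** *If $A_0$ is smooth, then $A$ equals the classical solution on the whole maximal interval of existence of the latter.*

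**(d) Long-time behaviour.** *Every sequence $t_j\to\infty$ has a subsequence along which $A(t_j)$ converges, smoothly in local gauges, to a smooth Yang–Mills connection on a bundle over $M\setminus\Sigma_\infty$. Here $\Sigma_\infty$ is closed and $\mathcal H^{n-4}(\Sigma_\infty)<\infty$.*

Parabolic Hausdorff measure refers to the metric $d(x,x')+|t-t'|^{1/2}$. The new cases are $n\ge5$. Uniqueness after the first singular time is not asserted.

### Method

Buffa, Collins and Pacchiano Camacho [BCP] construct the total variation flow on metric measure spaces by minimizing an exponentially weighted space-time functional. All their estimates come from minimality. They follow [BDM], and the method goes back to De Giorgi and Ilmanen; see [Il, ST], and [LSSW] for a recent application to harmonic maps. We apply this idea to
$$\mathcal W_\varepsilon(A)=\int_0^\infty e^{-t/\varepsilon}\Big(\|\partial_tA\|^2+\frac1\varepsilon\|F_A\|^2\Big)dt. \tag{1.4}$$

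This is a weighted Yang–Mills functional in dimension $n+1$. It is nonconvex and supercritical, so we work with minimizing sequences and their limiting energy measures, as Lin [Li] does for maps. Minimality makes these measures stationary. As in Ilmanen's work, they can then be viewed as translating solutions of the flow in one more dimension. This gives a monotonicity formula that is uniform in $\varepsilon$.

Two further ingredients replace the convexity available in [BCP].

* Section 2 shows that the curvature and the field equations pass to weak $L^2$ limits in every dimension. Compare Chen–Giron [CG], who treat connections bounded in $L^p$ with $p>2$.
* Section 3 proves a Coulomb gauge and regularity theorem for such limits. Caniato–Rivière [CR] proved a theorem of this kind for a differently defined class in dimension five. We need dimension $n+1\ge6$.

### Quoted facts

For $U\subset\mathbb R^m$ with $m\ge5$, put
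$$\|f\|_{M^p(U)}^p=\sup_{y,\ r>0}r^{4-m}\int_{B_r(y)\cap U}|f|^p .$$
Besides interior elliptic estimates and the parabolic mean value inequality, we use the following.

**(F1)** (Tao–Tian [TT, Theorem 4.6 and Corollary 3.4]; also Meyer–Rivière [MR].) Let $A$ be a smooth unitary connection on a fixed closed cube $Q$, with $\|F_A\|_{M^2(Q)}$ sufficiently small. Then $A$ is smoothly gauge equivalent to a connection $a$ with $d^*a=0$ and
$$\|\nabla a\|_{M^2(Q)}+\|a\|_{M^4(Q)}\le C\|F_A\|_{M^2(Q)}.$$

**(F2)** (Adams [Ad]; Chiarenza–Frasca [CF].) Put $\|f\|_{p,\lambda}^p=\sup r^{\lambda-m}\int_{B_r}|f|^p$, the supremum being over all balls. For $1<p<\lambda\le m$ and $1/q=1/p-1/\lambda$, the Riesz potential satisfies $\|I_1f\|_{q,\lambda}\le C\|f\|_{p,\lambda}$. Calderón–Zygmund operators are bounded on $M^2$.

**(F3)** (See [CSh], [We], [Wa2, §2.2].) On a manifold of bounded geometry, a smooth Yang–Mills flow satisfies
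$$(\partial_t-\Delta)|F|^2\le C(1+|F|)|F|^2.$$
A bound for $|F|$ on a backward parabolic cylinder gives bounds for all $|\nabla_A^jF|$ on the cylinder of half the radius.

**(F4)** (Radial gauge.) In the radial gauge centred at $z$, a smooth connection on a convex set satisfies
$$A(y)=\int_0^1s\,\iota_{y-z}F_A(z+s(y-z))\,ds.$$
In this gauge, bounds on the curvature and all its covariant derivatives give bounds on all derivatives of $A$.

## 2. Weak limits of connections

In Sections 2 and 3 we work on an open set $U\subset\mathbb R^m$ with Euclidean norms. A connection is a $\mathfrak g$-valued 1-form $A\in L^2_{\rm loc}(U)$.

### Covariant equations

Consider sections with values in a finite sum of copies of the standard or adjoint representation of $G$. Let $\mathcal T(U)$ be the space of compactly supported sections of class $W^{1,2}\cap L^\infty$. For $\varphi\in\mathcal T(U)$ we have $\nabla_A\varphi=d\varphi+A\cdot\varphi\in L^2$. Given $\Omega,J\in L^2_{\rm loc}$, set
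$$\ell(\varphi)=\int\langle\Omega,\nabla_A\varphi\rangle+\langle J,\varphi\rangle. \tag{2.1}$$

Mollifications $\varphi_j$ of $\varphi$ satisfy $\|\varphi_j\|_\infty\le\|\varphi\|_\infty$, and $\ell(\varphi_j)\to\ell(\varphi)$ by dominated convergence. So if $\ell$ vanishes on $C_c^\infty$, it vanishes on $\mathcal T$. Gauges preserve $\mathcal T$, and $\nabla_A(\sigma\varphi)=\sigma\nabla_{A^\sigma}\varphi$. Hence the equation $\ell=0$ for $(A,\Omega,J)$ implies the same equation for $(A^\sigma,\sigma^{-1}\Omega,\sigma^{-1}J)$.

For $F\in L^2_{\rm loc}$, the identity $F_A=F$ is equivalent to
$$D_A(Av)=Fv\qquad\text{for all }v\in\mathbb C^N. \tag{2.2}$$
This is a system of equations $\ell=0$ in which $\Omega$ is linear in $Av$ and $J$ is linear in $Fv$. If it holds, then $dA\in L^1_{\rm loc}$, and mollifying $s$ gives $D_A\nabla_As=Fs$ for every $s\in W^{1,2}\cap L^\infty$. Taking $s=\sigma v$ and using covariance, we obtain $F_{A^\sigma}=\sigma^{-1}F_A\sigma$.

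If $a=A^\sigma$ and $a'=A^{\sigma'}$ are both smooth, then $k=\sigma^{-1}\sigma'$ solves $dk=ka'-ak$ and is therefore smooth. Thus a connection that is locally smooth modulo gauge defines a smooth connection on a smooth bundle.

### Controlled connections

**Definition.** Let $\nu$ be a Radon measure on $U$. We say that $A$ is *controlled by $\nu$* if every ball $B\Subset U$, of radius $r$, carries a gauge $\sigma\in W^{1,2}(B;G)$ with
$$\int_B|A^\sigma|^2\le r^2\nu(\overline B).$$

**Lemma 2.1.** *A smooth connection is controlled by $2^{m+2}|F_A|^2dy$.*

*Proof.* By (F4), the radial gauge $\sigma_z$ centred at $z\in B$ satisfies
$$|A^{\sigma_z}(y)|^2\le4r^2\int_0^1|F_A|^2((1-s)z+sy)\,ds .$$
Integrate over $(y,z)\in B\times B$. Change variables in $y$ when $s\ge1/2$, and in $z$ when $s<1/2$. The result is at most $2^{m+2}r^2|B|\int_B|F_A|^2$, so some $z$ has the required property. ∎

**Lemma 2.2.** *Suppose that $A_k\rightharpoonup A$ in $L^2_{\rm loc}$, that $A_k$ is controlled by $\nu_k$, and that $\nu_k\rightharpoonup\nu$ as Radon measures.*

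1. *The connection $A$ is controlled by $\nu$.*
2. *Let $\Omega_k\rightharpoonup\Omega$ and $J_k\rightharpoonup J$ in $L^2_{\rm loc}$, and let $\ell_k,\ell$ be the corresponding functionals (2.1). Suppose that for every compact $K\subset U$,*
$$\sup\{|\ell_k(\varphi)|:\ \operatorname{supp}\varphi\subset K,\ \|\varphi\|_\infty+\|d\varphi\|_{L^2}\le1\}\to0 .$$
*Then $\ell=0$.*
3. *If $F_{A_k}\rightharpoonup F$ in $L^2_{\rm loc}$, then $F_A=F$.*

*Proof.* Fix a ball $B\Subset U$ of radius $r$, with controlling gauges $\sigma_k$. Since $d\sigma_k=\sigma_kA_k^{\sigma_k}-A_k\sigma_k$, these gauges are bounded in $W^{1,2}(B)$. A subsequence converges weakly and almost everywhere to a gauge $\sigma$. Then $A_k^{\sigma_k}\rightharpoonup A^\sigma$ in $L^2(B)$. Since $\limsup\nu_k(\overline B)\le\nu(\overline B)$, part 1 follows.

For part 2, first pass to a subsequence with $\nu_k+|\Omega_k|^2dy\rightharpoonup\lambda$ on $U$. With $B$ and $\sigma_k$ as above, and $\psi\in C_c^\infty(B)$, the hypothesis gives
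$$o(1)=\ell_k(\sigma_k\psi)=\int\langle\sigma_k^{-1}\Omega_k,d\psi\rangle+\langle\sigma_k^{-1}J_k,\psi\rangle+\langle\sigma_k^{-1}\Omega_k,A_k^{\sigma_k}\cdot\psi\rangle .$$
The first two terms converge to the corresponding terms of $\ell(\sigma\psi)$. By Cauchy–Schwarz, the third term is at most $Cr\lambda(\overline B)\|\psi\|_\infty+o(1)$ in absolute value. The third term of $\ell(\sigma\psi)$ obeys the same bound. Hence
$$|\ell(\sigma\psi)|\le Cr\lambda(\overline B)\|\psi\|_\infty.$$
By mollification this holds for all $\psi\in\mathcal T(B)$. Taking $\psi=\sigma^{-1}\varphi$ gives
$$|\ell(\varphi)|\le Cr\lambda(\overline B)\|\varphi\|_\infty\qquad(\varphi\in\mathcal T(B)). \tag{2.3}$$

This estimate involves neither the gauge nor any derivative of $\varphi$. Given $\varphi\in\mathcal T(U)$, split it by a partition of unity subordinate to balls of radius $r$ whose closures have bounded overlap. Summing (2.3) gives $|\ell(\varphi)|\le Cr\lambda(K')\|\varphi\|_\infty$, where $K'$ is a fixed compact neighbourhood of the support. Let $r\to0$.

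Part 3 is part 2 applied to (2.2). ∎

## 3. Regularity of controlled connections

Let $m\ge5$ and $Q_r=(-r,r)^m$.

**Theorem 3.1.** *There is $\eta_0=\eta_0(m,N)>0$ with the following property. Let $A$ be controlled by $\nu$ on $Q_2$. Suppose that, for some $\eta\le\eta_0$,*
$$\nu(B_r(y)\cap Q_2)\le\eta\, r^{m-4}\qquad\text{for all }y\text{ and }r .$$

1. *There is $\sigma\in W^{1,2}(Q_1;U(N))$ such that $a=A^\sigma$ satisfies*
$$d^*a=0,\qquad\|\nabla a\|_{M^2(Q_1)}+\|a\|_{M^4(Q_1)}\le C\sqrt\eta. \tag{3.1}$$
2. *Let $\langle\cdot,\cdot\rangle_y$ be a smooth family of inner products on 2-forms, uniformly within $\eta_0$ of the Euclidean one. Suppose also that $F_A\in L^2_{\rm loc}$ and that*
$$\int\langle F_A,D_A\varphi\rangle_y\,dy=0 \tag{3.2}$$
*for all $\mathfrak g$-valued test 1-forms $\varphi$. Then some gauge in $W^{1,2}_{\rm loc}(Q_1;G)$ makes $A$ smooth.*

*Proof of part 1.* We approximate $A$ by smooth connections on auxiliary bundles. These bundles are defined by approximate projections, as in the theory of almost flat bundles [CGM]. Matrix norms in this proof are operator norms.

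**Step 1: local frames.** Let $h>0$ be small. Choose a maximal $h/2$-separated set $\{y_i\}\subset\overline Q_1$ and put $B_i=B_h(y_i)$. The balls $9B_i$ lie in $Q_2$ and have bounded overlap. On a neighbourhood of $\overline Q_1$, choose smooth real functions $\chi_i$ supported in $B_i$, with $\sum\chi_i^2=1$ and $|d\chi_i|\le C/h$.

Let $\sigma_i$ be a controlling gauge on $6B_i$. Write $\nabla_A\sigma_i=d\sigma_i+A\sigma_i$, so that $|\nabla_A\sigma_i|=|A^{\sigma_i}|$. Put $\delta_l^2=h^{4-m}\nu(9B_l)$. Then
$$\delta_l^2\le C\eta,\qquad\sum_l\delta_l^2h^m\le Ch^4. \tag{3.3}$$

Write $i\sim j$ if $B_i\cap B_j\ne\emptyset$. In that case let $c_{ij}$ be the mean of $\sigma_i^*\sigma_j$ over $2B_i\cap2B_j$, a set that contains a ball of radius $h$. Otherwise let $c_{ij}=0$. Note that $c_{ji}=c_{ij}^*$.

Fix $l$. If $i\sim l$, then $2B_i\subset4B_l\subset6B_i\subset8B_l$. We have
$$d(\sigma_i^*\sigma_l)=(\nabla_A\sigma_i)^*\sigma_l+\sigma_i^*\nabla_A\sigma_l .$$
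Let $u_i\in U(N)$ be a nearest point to the mean of $\sigma_i^*\sigma_l$ over $4B_l$. The control and the Poincaré inequality give
$$\int_{4B_l}h^2|\nabla_A\sigma_i|^2+|\sigma_i-\sigma_lu_i^*|^2\le C\delta_l^2h^m. \tag{3.4}$$
It follows that
$$|c_{ij}-u_iu_j^*|\le C\delta_l\qquad\text{if }i\sim j,\ i\sim l,\ j\sim l. \tag{3.5}$$

**Step 2: a smooth bundle.** Define the smooth Hermitian block matrix $q=(\chi_i\chi_jc_{ij})_{ij}$, acting on $\bigoplus_i\mathbb C^N$. On $B_l\cap\overline Q_1$ define the block column $W=(\chi_iu_i)_i$. Then
$$W^*W=1,\qquad W^*dW=(dW^*)W=0,\qquad dW^*\wedge dW=0. \tag{3.6}$$

Only boundedly many blocks are nonzero at each point, so (3.5) gives
$$|q-WW^*|+h|d(q-WW^*)|\le C\delta_l .$$
For small $\eta_0$, the spectrum of $q$ therefore lies within $1/4$ of $\{0,1\}$. The formula
$$\Pi=\frac1{2\pi \mathrm i}\oint_{|\zeta-1|=1/2}(\zeta-q)^{-1}d\zeta$$
defines a smooth orthogonal projection of rank $N$ on all of $\overline Q_1$. By the resolvent identity and $|dW|\le C/h$,
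$$|\Pi-WW^*|+h|d(\Pi-WW^*)|\le C\delta_l\qquad\text{on }B_l\cap\overline Q_1. \tag{3.7}$$

The connection $\Pi d$ on the range of $\Pi$ has curvature $F_\Pi=\Pi\,(d\Pi\wedge d\Pi)\,\Pi$. The same expression with $WW^*$ in place of $\Pi$ vanishes, by (3.6). Hence $|F_\Pi|\le C\delta_lh^{-2}$ on $B_l\cap\overline Q_1$.

For $r\le h$, this gives $\int_{B_r(y)\cap Q_1}|F_\Pi|^2\le C\eta r^mh^{-4}\le C\eta r^{m-4}$. For $r\ge h$, it gives
$$\int_{B_r(y)\cap Q_1}|F_\Pi|^2\le C\sum_{B_l\cap B_r(y)\neq\emptyset}\nu(9B_l)\le C\nu(B_{11r}(y)\cap Q_2)\le C\eta r^{m-4}.$$

A bundle over a cube is trivial. So (F1) gives a smooth frame $Z$, with $Z^*Z=1$ and $ZZ^*=\Pi$, such that $a_h=Z^*dZ$ satisfies (3.1).

**Step 3: comparison with $A$.** Let $V=(\chi_i\sigma_i^*)_i$ and $\Psi_h=V^*Z$. Since $V^*V=1$, we have $|\Psi_h|\le1$. From $dZ=(d\Pi)Z+Za_h$ we obtain
$$d\Psi_h+A\Psi_h-\Psi_ha_h=(\nabla_AV^*)Z+V^*(d\Pi)Z. \tag{3.8}$$

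On $B_l\cap Q_1$, write $O(\beta)$ for a term whose squared $L^2$ norm is at most $C\beta^2h^m$. By (3.4),
$$V^*=\sigma_lW^*+O(\delta_l),\qquad\nabla_AV^*=\sigma_l\,dW^*+O(\delta_l/h).$$
By (3.7), $|Z-WW^*Z|\le C\delta_l$ pointwise. Hence the right side of (3.8) equals
$$\sigma_l\big[(dW^*)W+W^*d(WW^*)W\big]W^*Z+O(\delta_l/h).$$
The bracket vanishes by (3.6). Similarly, $\Psi_h^*\Psi_h=Z^*WW^*Z+O(\delta_l)=1+O(\delta_l)$. Summing over $l$ with (3.3) gives
$$\|d\Psi_h+A\Psi_h-\Psi_ha_h\|_{L^2(Q_1)}\le Ch,\qquad\|\Psi_h^*\Psi_h-1\|_{L^2(Q_1)}\le Ch^2 .$$

Thus $\Psi_h$ and $a_h$ are bounded in $W^{1,2}(Q_1)$. Along a sequence $h\to0$ they converge, weakly and almost everywhere, to limits $\sigma$ and $a$. The map $\sigma$ is unitary, $d\sigma+A\sigma=\sigma a$, and (3.1) passes to the limit. ∎

*Proof of part 2.* The orthogonal complement of $\mathfrak g$ in $\mathfrak u(N)$ is $\operatorname{Ad}G$-invariant. So (3.2) holds for all $\mathfrak u(N)$-valued $\varphi$, and by covariance it holds with $a$ in place of $A$. Since $d^*a=0$, it takes the form
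$$\Delta a=\operatorname{div}f_1+f_0,\qquad|f_1|\le C(\eta_0|\nabla a|+|a|^2),\quad|f_0|\le C|a|(|\nabla a|+|a|^2).$$

For a ball $B_R\subset Q_1$, put $\mathcal N(R)=\|\nabla a\|_{M^2(B_R)}+\|a\|_{M^4(B_R)}$. By Hölder's inequality and (3.1),
$$\|f_1\|_{M^2(B_R)}+\|f_0\|_{M^{4/3}(B_R)}\le C\sqrt{\eta_0}\,\mathcal N(R).$$
Let $w$ be the Newton potential of $\operatorname{div}(1_{B_R}f_1)+1_{B_R}f_0$. By (F2), $I_1$ maps $M^{4/3}$ to $M^2$ and $M^2$ to $M^4$. Together with the Calderón–Zygmund bound, this gives
$$\|\nabla w\|_{M^2}+\|w\|_{M^4}\le C\sqrt{\eta_0}\,\mathcal N(R).$$
The difference $a-w$ is harmonic in $B_R$, so $R|a-w|+R^2|\nabla(a-w)|\le C\mathcal N(R)$ on $B_{R/2}$. Therefore
$$\mathcal N(\beta R)\le C(\beta+\sqrt{\eta_0})\,\mathcal N(R)\qquad(0<\beta\le1/2).$$

Define $\alpha\in(0,1)$ by $4-2\alpha=4m/(2m-1)$. Choose $\beta$, and then $\eta_0$, so that $C(\beta+\sqrt{\eta_0})\le\beta^\alpha$. Iteration gives $\int_{B_r}|\nabla a|^2\le Cr^{m-4+2\alpha}$, locally uniformly in the centre. Now (F2), with $p=2$ and $\lambda=4-2\alpha$, gives $a\in L^{4m}_{\rm loc}$.

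Equation (3.2) and $d^*a=0$ also give a linear strongly elliptic system for $a$, with smooth coefficients and right side of the form $\operatorname{div}O(|a|^2)+O(|a||\nabla a|+|a|^3)$. Interior estimates improve $\nabla a\in L^p_{\rm loc}$ to $\nabla a\in L^{\tilde p}_{\rm loc}$, where
$$\frac1{\tilde p}=\max\Big\{\frac1p-\frac3{4m},\ \frac1{2m}\Big\}.$$
After finitely many steps $a\in W^{1,2m}_{\rm loc}$. The usual elliptic bootstrap then shows that $a$ is smooth.

It remains to restore the structure group. Every closed subgroup of a compact Lie group is the stabilizer of a vector in some finite-dimensional representation. Choose such a vector $v$ for $G\subset U(N)$. Since $\nabla_Av=0$, we have $\nabla_a(\sigma^{-1}v)=0$. Thus $\sigma^{-1}v$ is a smooth map into the orbit $U(N)/G$. Over the cube it can be written as $kv$, with $k$ smooth and $U(N)$-valued. Then $\sigma k$ is $G$-valued, and $A^{\sigma k}=a^k$ is smooth. ∎

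## 4. The weighted variational problem and the proof of (a)

From now on $m=n+1$ and $X=M\times(0,\infty)$. For $0<\varepsilon\le1$, equip $X$ with the metric
$$g_\varepsilon=g+\varepsilon^{-1}dt^2 .$$
Its volume element is $\varepsilon^{-1/2}dx\,dt$. The field $\partial_t$ is parallel and is the gradient of $t/\varepsilon$. Differential operators on $X$ refer to $g_\varepsilon$.

A path $A(t)$ is a connection over $X$ with no $dt$-component. Its curvature is $\mathbb F=F_A+dt\wedge\partial_tA$, and $|\mathbb F|_{g_\varepsilon}^2=|F_A|^2+\varepsilon|\partial_tA|^2$. So (1.4) is the restriction to paths of the gauge-invariant functional
$$\mathcal W_\varepsilon=\frac1\varepsilon\int_Xe^{-t/\varepsilon}|\mathbb F|^2_{g_\varepsilon}\,dx\,dt .$$

### Minimizing sequences

Fix $\varepsilon$, and choose smooth connections $A_0^k\to A_0$ in $W^{1,2}\cap L^4$. Among all smooth connections on $\mathcal P\times[0,\infty)$ that restrict to $A_0^k$ at $t=0$, choose $A_k$ within $1/k$ of the infimum of $\mathcal W_\varepsilon$. By parallel transport in $t$, we may assume that $A_k$ has no $dt$-component. Comparison with the constant path gives $\limsup_k\mathcal W_\varepsilon(A_k)\le\mathcal E_0$.

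After passing to a subsequence, $A_k-A_0\rightharpoonup A_\varepsilon-A_0$ in $W^{1,2}(0,T;L^2)$ for every $T$, and $A_\varepsilon(0)=A_0$. We may also assume that, as Radon measures on $X$,
$$|\mathbb F_k|^2_{g_\varepsilon}dx\,dt\rightharpoonup e_\varepsilon,\qquad|\partial_tA_k|^2dx\,dt\rightharpoonup\kappa_\varepsilon,\qquad\langle\iota_Y\mathbb F_k,\iota_Z\mathbb F_k\rangle_{g_\varepsilon} dx\,dt\rightharpoonup S_\varepsilon(Y,Z)$$
for all continuous vector fields $Y,Z$. The tensor-valued measure $S_\varepsilon$ is symmetric and nonnegative, and
$$\operatorname{tr}S_\varepsilon=2e_\varepsilon,\qquad S_\varepsilon(\partial_t,\partial_t)=\kappa_\varepsilon,\qquad\varepsilon\kappa_\varepsilon\le e_\varepsilon,\qquad\int e^{-t/\varepsilon}de_\varepsilon\le\varepsilon\mathcal E_0. \tag{4.1}$$

By Lemmas 2.1 and 2.2, the curvature $\mathbb F_\varepsilon$ of $A_\varepsilon$ is the weak limit of $\mathbb F_k$. In particular $|\mathbb F_\varepsilon|_{g_\varepsilon}^2dx\,dt\le e_\varepsilon$. The same lemmas give two kinds of control, with constants independent of $\varepsilon$:

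* In a fixed product chart $(x,t)$, $A_\varepsilon$ is controlled by $C(e_\varepsilon+\kappa_\varepsilon)$.
* In a chart where $g_\varepsilon$ is within a factor two of the Euclidean metric, $A_\varepsilon$ is controlled by $C\varepsilon^{-1/2}e_\varepsilon$.

**Lemma 4.1.** *For all smooth compactly supported $\operatorname{ad}\mathcal P$-valued 1-forms $\varphi$ and vector fields $Z$ on $X$,*
$$\int_Xe^{-t/\varepsilon}\langle\mathbb F_\varepsilon,D_{A_\varepsilon}\varphi\rangle_{g_\varepsilon}dx\,dt=0, \tag{4.2}$$
$$\int\operatorname{div}Z\,de_\varepsilon=2\int\nabla Z:dS_\varepsilon+2\int dS_\varepsilon(\partial_t,Z). \tag{4.3}$$

*Proof.* Let $\varphi$ have support in a fixed compact set and norm at most one in $W^{1,2}\cap L^\infty$. The curvature of $A_k+\lambda\varphi$ is $\mathbb F_k+\lambda D_{A_k}\varphi+\lambda^2\varphi\wedge\varphi$, and $D_{A_k}\varphi$ is bounded in $L^2$. So for $|\lambda|\le1$,
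$$-\frac1k\le\mathcal W_\varepsilon(A_k+\lambda\varphi)-\mathcal W_\varepsilon(A_k)\le\frac{2\lambda}\varepsilon\int e^{-t/\varepsilon}\langle\mathbb F_k,D_{A_k}\varphi\rangle_{g_\varepsilon}+C\lambda^2,$$
with $C$ independent of $k$ and $\varphi$. Taking $\lambda=\pm k^{-1/2}$ shows that the integral is $O(k^{-1/2})$, uniformly in $\varphi$. By mollification, this bound extends to $\varphi\in\mathcal T$. Lemma 2.2(2), applied in charts, gives (4.2).

Next let $Y$ be a smooth compactly supported vector field. Lift its flow to the bundle using a fixed smooth connection, and push $A_k$ forward by the time-$\lambda$ map. This gives a competitor. By a change of variables, its energy is
$$\mathcal W_\varepsilon(A_k)+\frac\lambda\varepsilon\int\Big(\operatorname{div}(e^{-t/\varepsilon}Y)|\mathbb F_k|^2-2e^{-t/\varepsilon}\sum_{a,b}\nabla_aY_b\langle\iota_a\mathbb F_k,\iota_b\mathbb F_k\rangle\Big)dx\,dt+O(\lambda^2),$$
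uniformly in $k$, where the indices refer to a $g_\varepsilon$-orthonormal frame. As before, the coefficient of $\lambda$ tends to zero. Let $k\to\infty$ and put $Y=e^{t/\varepsilon}Z$ to obtain (4.3). ∎

### The energy estimate

The following argument is a version of the approximate-energy method of [ST]. Let $\bar e_\varepsilon$ and $\bar\kappa_\varepsilon$ be the projections of $e_\varepsilon$ and $\kappa_\varepsilon$ to the $t$-axis, and put $E_\varepsilon=\bar e_\varepsilon-2\varepsilon\bar\kappa_\varepsilon$. Taking $Z=\zeta(t)\partial_t$ in (4.3) gives
$$E_\varepsilon'=-2\bar\kappa_\varepsilon$$
in distributions. Thus $E_\varepsilon$ is a nonincreasing function, which we take to be right-continuous, and
$$(e^{-t/\varepsilon}E_\varepsilon)'=-\varepsilon^{-1}e^{-t/\varepsilon}\bar e_\varepsilon .$$
By (4.1), the monotone function $e^{-t/\varepsilon}E_\varepsilon$ is integrable, so it tends to zero at infinity. Hence
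$$e^{-t/\varepsilon}E_\varepsilon(t)=\varepsilon^{-1}\int_{(t,\infty)}e^{-t'/\varepsilon}d\bar e_\varepsilon(t')\in[0,\mathcal E_0].$$
In particular $E_\varepsilon\geq 0$ and $E_\varepsilon(0+)\le\mathcal E_0$. We conclude that
$$\bar e_\varepsilon=E_\varepsilon\,dt+2\varepsilon\bar\kappa_\varepsilon,\qquad0\le E_\varepsilon(t)\le\mathcal E_0-2\bar\kappa_\varepsilon((0,t]). \tag{4.4}$$
It follows that $2\kappa_\varepsilon(X)\le\mathcal E_0$, and that $e_\varepsilon(M\times I)\le\mathcal E_0(|I|+\varepsilon)$ for every interval $I$.

### Proof of Theorem 1(a)

Since $|\partial_tA_\varepsilon|^2dx\,dt\le\kappa_\varepsilon$, we can choose a sequence $\varepsilon\to0$ along which
$$A_\varepsilon-A_0\rightharpoonup A-A_0\ \text{ in }W^{1,2}(0,T;L^2)\text{ for all }T,\qquad e_\varepsilon\rightharpoonup\mu,$$
and along which $\kappa_\varepsilon$ and $F_{A_\varepsilon}$ also converge weakly. From now on $\varepsilon$ belongs to this sequence.

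By Lemma 2.2(3) in product charts, $F_{A_\varepsilon}\rightharpoonup F_A$. In (4.2) take $\varphi=e^{t/\varepsilon}\psi$, where $\psi$ has no $dt$-component. With $D$ now denoting the spatial derivative, this gives
$$\int_X\langle\partial_tA_\varepsilon,\psi+\varepsilon\partial_t\psi\rangle+\langle F_{A_\varepsilon},D_{A_\varepsilon}\psi\rangle=0 .$$
Lemma 2.2(2) now gives (1.3) for compactly supported $\psi$. Since (1.3) contains no time derivative of $\psi$, cutting off in time removes the support restriction.

By (4.4) and lower semicontinuity, for $0<t_1<t_2$,
$$\int_{t_1}^{t_2}\|F_A\|^2\le\mu(M\times(t_1,t_2))\le(t_2-t_1)\Big(\mathcal E_0-2\int_0^{t_1}\|\partial_tA\|^2\Big). \tag{4.5}$$
This proves (1.2) for almost every $t$. The path $A(t)$ is continuous in $L^2$, so $F_{A(t)}$ is continuous in distributions. Hence (1.2) holds for every $t$. ∎

## 5. Monotonicity

From here on, constants may depend on $M$, $G$ and $\mathcal E_0$. They do not depend on $\varepsilon$.

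By truncating the squared distance, fix a smooth function $\rho$ on $M\times M$ that equals $d^2$ near the diagonal and satisfies $8c_0d^2\le\rho\le d^2$ for some $c_0>0$. Its derivatives in the first variable satisfy
$$|\nabla^2\rho-2g|\le C\rho,\qquad\big||\nabla\rho|^2-4\rho\big|\le C\rho^2. \tag{5.1}$$

For $z=(x,t)$, put $P_r(z)=B_r(x)\times(t-r^2,t+r^2)$ and
$$\mathcal M_\varepsilon(z,r)=\varepsilon^{-1/2}r^{4-m}\,e_\varepsilon\big(B_r(x)\times(t-\sqrt\varepsilon\, r,\ t+\sqrt\varepsilon\, r)\big).$$
This is the scale-invariant energy at radius $r$ in the metric $g_\varepsilon$. For $z_0=(x_0,t_0)$, put
$$\theta(z_0,R)=R^{2-n}\int_{M\times(t_0-4R^2,\,t_0+4R^2)}e^{-c_0d(x,x_0)^2/R^2}\,d\mu .$$

**Proposition 5.1.** *There is $C_0$ with the following property. Let $0<R\le1$ and $t_0\ge16R^2$. Then for all sufficiently small $\varepsilon$, depending on $z_0$ and $R$,*
$$\mathcal M_\varepsilon(z,r)\le C_0\big(\theta(z_0,R)+R^6\big)\qquad\text{for all }z\in P_R(z_0),\ 0<r\le R/2 .$$

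*Proof.* Let $z=(x_1,t_1)$, $t'=t_1+r^2$ and $\rho=\rho(\cdot,x_1)$. For $0<s\le R^2$ define
$$\gamma_s(t)=\frac1{\sqrt{4\pi\varepsilon s}}\exp\Big(-\frac{(t-t'+s)^2}{4\varepsilon s}\Big),\qquad u_s(x,t)=s^{-n/2}e^{-\rho(x)/4s}\gamma_s(t).$$
The centre $t'-s$ of $\gamma_s$ lies within $2R^2$ of $t_0$. Therefore
$$|t-t'+s|\ge\tfrac13|t-t_0|\ge R^2\qquad\text{whenever }|t-t_0|\ge3R^2. \tag{5.2}$$
We have $\partial_s\gamma=\varepsilon\partial_t^2\gamma+\partial_t\gamma$. Together with (5.1), this gives
$$|(\partial_s-\Delta-\partial_t)u|\le C\Big(\frac\rho s+\frac{\rho^2}{s^2}\Big)u,\qquad\nabla^2\log u\ge-\Big(\frac1{2s}+\frac{C\rho}s\Big)g_\varepsilon. \tag{5.3}$$

Choose a smooth cutoff $0\le\chi(t)\le1$ that vanishes for $t\le t_0/4$ and equals one for $t\ge t_0/2$. Set
$$\Theta(s)=s^2\int\chi u_s\,de_\varepsilon .$$

Apply (4.3) with $Z=\chi uY$, where $Y=\nabla\log u+\partial_t$. This field is admissible by truncation, since it has Gaussian decay in $t$ and the mass of $e_\varepsilon$ grows at most linearly. Using $\nabla^2u=u\nabla^2\log u+u^{-1}du\otimes du$, we obtain
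$$\int\chi(\Delta u+\partial_tu)\,de_\varepsilon=2\int\chi u\,\nabla^2\log u:dS_\varepsilon+2\int\chi u\,dS_\varepsilon(Y,Y)+\mathcal R .$$
Here $\mathcal R$ collects the terms containing $\chi'$. By (5.2),
$$|\mathcal R|\le C(t_0)\,(\varepsilon s)^{-m/2-1}e^{-R^4/(4\varepsilon s)}.$$
So $|\mathcal R|\le1$ for small $\varepsilon$, uniformly in $z$, $r$ and $s$.

Since $S_\varepsilon\ge0$ and $\operatorname{tr}S_\varepsilon=2e_\varepsilon$, (5.3) yields
$$\Theta'(s)\ge-Cs^2\int\chi u\Big(\frac\rho s+\frac{\rho^2}{s^2}\Big)de_\varepsilon-s^2 .$$
Where $\rho/s\le s^{-1/4}$, the bracket is at most $2s^{-1/2}$. Elsewhere, the product of $u$ and the bracket is at most $Cs^{1/2}\gamma_s$. Moreover, (4.4) gives
$$\int\gamma_s\,de_\varepsilon\le\mathcal E_0\big(1+\sqrt{\varepsilon/s}\,\big)\le2\mathcal E_0s^{-1/2}.$$
Hence $\Theta'\ge-Cs^{-1/2}\Theta-Cs^2$. Integrating, we find
$$\Theta(r^2)\le C\Theta(s)+CR^6\qquad\text{for }R^2/2\le s\le R^2. \tag{5.4}$$

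On the set defining $\mathcal M_\varepsilon(z,r)$ we have $\chi=1$ for small $\varepsilon$, and $u_{r^2}\ge c\,\varepsilon^{-1/2}r^{-m}$. Thus $\mathcal M_\varepsilon(z,r)\le C\Theta(r^2)$. Also $\rho(x)/4\ge c_0d(x,x_0)^2-2c_0R^2$. Averaging (5.4) over $s$ therefore gives
$$\mathcal M_\varepsilon(z,r)\le CR^{2-n}\int e^{-c_0d(x,x_0)^2/R^2}\Big(\int_{R^2/2}^{R^2}\gamma_s(t)\,ds\Big)de_\varepsilon+CR^6 .$$

The inner integral is at most $\sqrt2$. By (5.2), the contribution of $|t-t_0|>3R^2$ tends to zero with $\varepsilon$, uniformly in $z$ and $r$. On the remaining compact set we use $e_\varepsilon\rightharpoonup\mu$. The right side is then at most $C\theta(z_0,R)+CR^6+o(1)$, uniformly in $z$ and $r$. For small $\varepsilon$ the last term is at most $R^6$. ∎

## 6. Regularity where the density is small

**Proposition 6.1.** *There is $\eta_1>0$ with the following property. Suppose that $t_0\ge16R^2$ and $\theta(z_0,R)+R^6\le\eta_1$. Then a time-independent gauge transforms $A$ into a smooth solution of the flow on $P_{R/8}(z_0)$. Its $C^j$ norms are bounded by constants $C(j,R)$ independent of $z_0$.*

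*Proof.* Take $\eta_1$ so small that $R$ is less than one and less than half the injectivity radius. Let $\varepsilon$ be small. Proposition 5.1 gives
$$\mathcal M_\varepsilon(z,r)\le C_0\eta_1\qquad(z\in P_R(z_0),\ r\le R/2). \tag{6.1}$$

**Step 1: $A_\varepsilon$ is smooth modulo gauge.** Fix $z\in P_R(z_0)$. Take $g_\varepsilon$-normal coordinates at $z$, and rescale a small cube $Q_{2\lambda}$ to $Q_2$. Here $\lambda$ may depend on $\varepsilon$ and $z$.

Under this rescaling, a controlling measure $\nu$ becomes $\lambda^{4-m}\nu(\lambda\,\cdot)$. Since $A_\varepsilon$ is controlled by $C\varepsilon^{-1/2}e_\varepsilon$, (6.1) gives the hypothesis of Theorem 3.1 with $\eta=C\eta_1$. For small $\lambda$, a constant multiple of (4.2) has the form (3.2), with inner products as close to the Euclidean one as we wish.

So if $\eta_1$ is small, $A_\varepsilon$ is smooth modulo gauge near every point of $P_R(z_0)$. It defines a smooth connection on a smooth bundle over this cylinder. Choose a trivialization that is parallel in $t$, and let $a_\varepsilon(x,t)$ be the connection form. Equation (4.2) says that $D^*(e^{-t/\varepsilon}\mathbb F)=0$, that is,
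$$\partial_ta_\varepsilon=\iota_{\partial_t}\mathbb F=-D^*\mathbb F. \tag{6.2}$$
Here $\mathbb F$ is the space-time curvature of $a_\varepsilon$, and $D^*$ refers to $g_\varepsilon$.

**Step 2: a flow in dimension $n+1$.** Define
$$\bar A(x,\tau,t)=a_\varepsilon(x,t+\sqrt\varepsilon\,\tau),\qquad x\in B_R(x_0),\quad|\tau|<R,\quad|t-t_0|<R^2/2 .$$
For each $t$, the map $(x,\tau)\mapsto(x,t+\sqrt\varepsilon\,\tau)$ is an isometry from $g+d\tau^2$ to $g_\varepsilon$. By (6.2), $\bar A$ is therefore a smooth Yang–Mills flow on a domain in $(M\times\mathbb R,\ g+d\tau^2)$. Neither the domain nor the metric depends on $\varepsilon$.

Put $f=|F_{\bar A}|^2$, and let $P_r^-(w)$ denote the backward parabolic cylinder with top centre $w$ in $(M\times\mathbb R)\times\mathbb R$. By (6.1), every such cylinder in the domain with $r\le R/2$ satisfies
$$\int_{P_r^-(w)}f\le C_0\eta_1r^{m-2}. \tag{6.3}$$

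We now use Schoen's point-selection argument. Let $r_0=R/4$, and let $w=(x,\tau,t)$ satisfy $d(x,x_0)<R/4$, $|\tau|<R/4$ and $|t-t_0|<R^2/4$. We may assume $f(w)>0$. Choose $r_1\in[0,r_0)$ to maximize
$$(r_0-r)^4\max_{\overline{P_r^-(w)}}f ,$$
where the cylinder is the point $w$ if $r=0$. Let the inner maximum for $r=r_1$ be attained at $w_1$. Write $f(w_1)=\lambda^{-4}$ and $r_2=(r_0-r_1)/2$. Then $f\le16\lambda^{-4}$ on $P_{r_2}^-(w_1)$.

If $\lambda\le r_2$, then (F3) gives $(\partial_t-\Delta)f\le C\lambda^{-2}f$ on $P_\lambda^-(w_1)$. The mean value inequality and (6.3) then give
$$\lambda^{-4}\le C\lambda^{-m-2}\int_{P_\lambda^-(w_1)}f\le C\eta_1\lambda^{-4},$$
which is impossible for small $\eta_1$. Hence $\lambda>r_2$, and so $r_0^4f(w)\le(r_0-r_1)^4f(w_1)\le16$.

**Step 3: the limit.** By (F3), all covariant derivatives of $F_{\bar A}$ in $(x,\tau)$ are bounded at $\tau=0$ over $P_{R/8}(z_0)$, by constants depending only on their order and on $R$. The flow equation expresses $\partial_t\bar A$, and all time derivatives of these tensors, in terms of them. Thus $F_{a_\varepsilon}$, $\partial_ta_\varepsilon$ and all their covariant derivatives in $(x,t)$ are bounded independently of $\varepsilon$.

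Apply (F4) in fixed product coordinates on $P_{R/8}(z_0)$. We obtain gauges $\sigma_\varepsilon$ such that $A_\varepsilon^{\sigma_\varepsilon}$ is bounded in every $C^j$. As in Lemma 2.2, the $\sigma_\varepsilon$ are bounded in $W^{1,2}$. A subsequence converges to a gauge $\sigma$ for which $A^\sigma$ is smooth, with the same bounds.

A further smooth gauge, given by parallel transport from $t=t_0$, removes the $dt$-component of $A^\sigma$ and keeps bounds of the same kind. Call the combined gauge $\sigma$ again. Neither $A$ nor $A^\sigma$ has a $dt$-component, so $\partial_t\sigma=0$. By covariance of (1.3), $A^\sigma$ solves the flow. ∎

## 7. Completion of the proof

### Proof of (b)

Let $\Sigma$ be the set of points near which no time-independent gauge makes $A$ smooth. This set is closed. Fix $\delta>0$.

Apply Proposition 5.1 at points with $t_0\ge\delta/2$, using the fixed radius $R=\min\{1,\sqrt{\delta/32}\}$. By (4.5), $\theta(z_0,R)\le8\mathcal E_0R^{4-n}$. Integrate the resulting bound on $\mathcal M_\varepsilon((x,t),r)$ in $t$, use Fubini's theorem, and let $\varepsilon\to0$. This gives
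$$\mu(B_r(x)\times I)\le\Lambda_\delta\,r^{n-4}|I| \tag{7.1}$$
for all $x\in M$, all intervals $I\subset(\delta/2,\infty)$, and $r\le R/2$. After increasing $\Lambda_\delta$, (4.5) extends this to all $r>0$.

Let $z_0\in\Sigma$ with $t_0\ge\delta$. By Proposition 6.1, $\theta(z_0,R)\ge\eta_1/2$ for all $R$ below a threshold depending only on $\delta$. By (7.1), the contribution to $\theta(z_0,R)$ from outside $B_{LR}(x_0)$ is at most
$$8\Lambda_\delta\sum_{j\ge0}(2^{j+1}L)^{n-4}e^{-c_04^jL^2}.$$
Choose $L=L(\delta)\ge2$ so that this is at most $\eta_1/4$. With $r=LR$ we obtain
$$\mu(P_r(z_0))\ge c_\delta r^{n-2}\qquad(0<r\le r_\delta). \tag{7.2}$$

Take a maximal disjoint family of cylinders $P_r(z_i)$ centred in $\Sigma\cap(M\times[\delta,T])$. By (7.2) and (4.5), it has at most $C(\delta,T)r^{2-n}$ members. The cylinders $P_{2r}(z_i)$ cover the set. Letting $r\to0$ proves the bound on the parabolic Hausdorff measure.

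For a single slice $\Sigma_t$ with $t\ge\delta$, the disjoint cylinders lie in a slab of $\mu$-measure at most $2\mathcal E_0r^2$. So there are at most $C(\delta)r^{4-n}$ of them, and $\mathcal H^{n-4}(\Sigma_t)\le C(\delta)$. ∎

### Proof of (c)

This proof uses only (a). Let $A'$ be a smooth solution on $[0,T]$ with $A'(0)=A_0$. Put $b=A-A'$, $F=F_A$ and $F'=F_{A'}$.

Let $\Phi(t)$ be a smooth family of 2-forms. Then
$$\int_M\langle F,\Phi\rangle=\int_M\langle F',\Phi\rangle+\langle b,D_{A'}^*\Phi\rangle+\langle b\wedge b,\Phi\rangle .$$
Since $b\in W^{1,2}(0,T;L^2)$, this is absolutely continuous in $t$, with derivative
$$\int_M\langle\partial_tA,D_{A'}^*\Phi\rangle+\langle[b\wedge\partial_tA],\Phi\rangle+\langle F,\partial_t\Phi\rangle .$$

Take $\Phi=F'$. Then $D_{A'}^*F'=-\partial_tA'$ and $\partial_tF'=D_A\partial_tA'-[b\wedge\partial_tA']$. Using (1.3) with $\psi=\partial_tA'$, we obtain
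$$\int_M\langle F,F'\rangle(t)=\mathcal E_0+\int_0^t\!\!\int_M-2\langle\partial_tA,\partial_tA'\rangle+\langle[b\wedge\partial_tb],F'\rangle-\langle[b\wedge\partial_tA'],F-F'\rangle .$$
Combine this with (1.2) and the energy identity for $A'$. Since $F'$ and $\partial_tA'$ are bounded,
$$\|F-F'\|^2(t)+2\int_0^t\|\partial_tb\|^2\le C\int_0^t\|b\|\big(\|\partial_tb\|+\|F-F'\|\big),$$
where $C$ depends on $A'$. Also $\|b(t)\|^2\le2\int_0^t\|b\|\,\|\partial_tb\|$.

Add these two inequalities and absorb the terms in $\|\partial_tb\|$ by Young's inequality. The function $y=\|b\|^2+\|F-F'\|^2$ then satisfies $y(t)\le C\int_0^ty$. Gronwall's lemma gives $b=0$. ∎

### Proof of (d)

Pass to a subsequence such that the translates of $\mu$ by $-t_j$ converge to a measure $\mu^\infty$ on $M\times\mathbb R$. This measure satisfies (7.1) on all intervals, and $\mu^\infty(M\times I)\le\mathcal E_0|I|$. In particular it gives no mass to time slices. Define $\theta^\infty$ from $\mu^\infty$ as $\theta$ was defined from $\mu$. Then $\theta((x,t_j),R)\to\theta^\infty((x,0),R)$ for all $x$ and $R$. Put
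$$\Sigma_\infty=\{x\in M:\ \theta^\infty((x,0),R)+R^6\ge\eta_1\text{ for all }R>0\}.$$
This set is closed, because $\theta^\infty$ is continuous in $x$. The covering argument for a time slice in the proof of (b) gives $\mathcal H^{n-4}(\Sigma_\infty)<\infty$.

If $x\notin\Sigma_\infty$, then Proposition 6.1 applies at $(x,t_j)$ with a fixed $R$, for all large $j$. In suitable gauges, a subsequence of the flows $A(t_j+\cdot)$ therefore converges smoothly near $(x,0)$. By (1.2),
$$\int_{t_j-1}^\infty\|\partial_tA\|^2\to0 .$$
So the limit is independent of time, and hence is a Yang–Mills connection.

Take a diagonal subsequence over a countable cover of $M\setminus\Sigma_\infty$. The transition maps satisfy $dk=ka'-ak$, so a further diagonal subsequence of them converges smoothly. Their limits define a bundle over $M\setminus\Sigma_\infty$, on which the local limits form a smooth Yang–Mills connection. This completes the proof of Theorem 1. ∎
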